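\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\bar d}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{End-time regularity theorem for volume-preserving flat flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an $\eps$-regularity theorem for flat flow solutions of the
volume-preserving mean curvature flow in $\R^{n+1}$, for every $n\geq2$: near a
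hyperplane of multiplicity one the flow is a smooth graph, and all spatial
derivatives are controlled up to the end-time. The proof uses neither Brakke's
inequality nor a monotonicity formula, and the Lagrange multiplier is only
square integrable. It follows that, at almost every time, the $\Ha^n$-measure of
the singular set is at most the perimeter lost in the limit of the scheme. In
particular, the flow is smooth almost everywhere if no perimeter is lost. We
also extend to all dimensions the eventual regularity theorem of Arya, Jeon and
Julin.
\end{abstract}

\maketitle

\section{Introduction}

Bounded sets $E_t\subset\R^{n+1}$ evolve by volume-preserving mean curvature
flow if the outer normal velocity of $\partial E_t$ is
\begin{equation}\label{law}
V=\lambda(t)-H,
\end{equation}
where $H$ is the mean curvature and the multiplier $\lambda(t)$ keeps $|E_t|$
constant. Classical solutions can become singular. The minimizing movements
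scheme of \cite{ATW,LS}, adapted to \eqref{law} in \cite{MSS,J}, produces a
global solution called a \emph{flat flow}. It agrees with the classical solution
while the latter exists \cite{JN2,J}. We are concerned with its regularity
afterwards.

For the unconstrained flow, the basic tool is Brakke's regularity theorem
\cite{Br,KT}, which Stuvard and Tonegawa \cite{ST} extended up to the end-time.
Arya, Jeon and Julin \cite{AJJ} identified three obstacles to such a theorem for
\eqref{law}. Flat flows are not known to satisfy Brakke's inequality; Huisken's
monotonicity formula is not available; and $\lambda$ is only known to be in
$L^2_{\rm loc}$, a borderline case excluded in \cite{KT,ST}. They overcame these
obstacles in $\R^2$ and $\R^3$ at large times. In $\R^3$ they control the
multiplicity through the Willmore energy and the Li--Yau inequality, an argument
which, as they point out, does not extend to higher dimensions.

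Here we prove the regularity theorem in every dimension and at every positive
time. To state it, let $\mu_t$ be the limit of the perimeter measures of the
approximating sets. Its total mass $p(t)$ is non-increasing, and
$p(t)\geq P(E_t)$. Let $K$ be the space-time support of $\mu_t\,dt$, with time
slices $K_t$, and let $\lambda$ be the weak limit of the discrete multipliers.
Precise definitions are in Section~\ref{s:main}. Throughout, $n\geq2$.

\begin{theorem}\label{main1}
There exists $\eps_0=\eps_0(n,|E_0|,P(E_0))>0$ with the following property. Let
$\{E_t\}$ be a volume-preserving flat flow, $x_0\in\R^{n+1}$, $t_0>0$, $|e|=1$ and
$0<r\leq\min\{\eps_0,\sqrt{t_0}/3\}$. Suppose that:
\begin{enumerate}
\item $\int_{t_0-r^2}^{t_0}\mu_t(B_r(x_0))\,dt\leq\frac32\omega_nr^{n+2}$;
\item for $t\in(t_0-r^2,t_0]$, the set $K_t\cap B_r(x_0)$ lies in the slab
$\{|(x-x_0)\cdot e|\leq\eps_0r\}$, and, up to null sets, $E_t$ contains the part
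of $B_r(x_0)$ below the slab and misses the part above it;
\item $p(t_0-r^2)-p(t_0-)\leq\eps_0$.
\end{enumerate}
Then, for every $t\in(t_0-(r/64)^2,t_0]$, the set $K_t\cap B_{r/64}(x_0)$ is a
$C^\infty$ graph over $e^\perp$ which bounds $E_t$ in that ball. Its second
fundamental form satisfies $|\nabla^\ell A|\leq C_\ell r^{-\ell-1}$ for all
$\ell\geq0$, and \eqref{law} holds pointwise on it for a.e.\ $t$.
\end{theorem}

Assumption (1) rules out several parallel sheets, and (2) is the flatness.
Assumption (3) holds at every $t_0$ once $r$ is small, because $p$ is monotone.
No assumption is made on the flow after $t_0$. The full statement,
Theorem~\ref{main}, measures flatness from a plane moving with speed $\lambda$
and gives estimates linear in the height.

Call a point of $K$ \emph{regular} if, in a space-time neighborhood, the sets
$K_t$ are smooth hypersurfaces which bound $E_t$, depend continuously on $t$ in
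$C^\infty$, and satisfy \eqref{law} for a.e.\ $t$. The other points of $K$ form a
closed set $\mathrm{Sing}$. The first consequence is partial regularity.

\begin{theorem}\label{main2}
For every volume-preserving flat flow and a.e.\ $t>0$, $\Ha^n$-almost every point
of $\partial^*E_t$ at which $\mu_t$ has density one is regular, and
\[
\Ha^n(\mathrm{Sing}_t)\leq p(t)-P(E_t).
\]
In particular, if the approximating perimeters converge to $P(E_t)$ for a.e.\
$t$, then $\Ha^n(\mathrm{Sing}_t)=0$ for a.e.\ $t$.
\end{theorem}

The second consequence was proved for $n\leq2$ in
\cite[Theorem 1.1 and Remark 1.2]{AJJ}.

\begin{theorem}\label{main3}
Let $\{E_t\}$ be a volume-preserving flat flow with $|E_0|=|B_\varrho|$, and
suppose that
\[
\liminf_{t\to\infty}P(E_t)<2^{\frac1{n+1}}P(B_\varrho).
\]
Then after a finite time $E_t$ is a smooth classical solution of \eqref{law}, and
it converges to a ball exponentially fast in every $C^\ell$ norm.

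The same holds, with a union of $N$ disjoint balls as the limit, if instead
$|E_{t_j}\triangle F_j|\to0$ for some $t_j\to\infty$, where each $F_j$ has volume
$|E_0|$ and consists of $N$ equal balls whose mutual distances are bounded below
by a positive constant independent of $j$.
\end{theorem}

Two questions remain open. Like Brakke's theorem, Theorem~\ref{main2} says
nothing about points of higher multiplicity. Also, we do not decide whether
singularities persist at large times near points where two limiting balls touch.

\medskip

We comment on earlier work. Convergence of the perimeters is the hypothesis under
which flat flows were shown to be distributional solutions in \cite{LS,MSS,J}.
To our knowledge, no partial regularity theorem for volume-preserving flat flows
was available under that hypothesis, even for $n=2$. De Gennaro and Stuvard
\cite{DeGS} recently proved that limits of the \emph{unconstrained} scheme are
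Brakke flows when $n\leq6$, so that \cite{KT,ST} apply to them. For \eqref{law}
in $\R^2$ and $\R^3$, convergence to unions of balls up to translations is due to
Julin and Niinikoski \cite{JN}. An exponential rate for separated balls in $\R^3$
was obtained in \cite{JMOS}.

\medskip

The proof is organized around the main idea of \cite{ST}. There, an energy
inequality and a static estimate at times of moderate curvature control the
excess of area after a waiting time, and the waiting time shrinks with the height
of the flow. One can then center the blow-up at the end-time, since a one-sided
bound takes care of the last instants. We observe that this mechanism does not
need the sharp constants in Brakke's inequality. A crude local energy inequality,
obtained by cutting and pasting consecutive minimizers, already prevents the
multiplicity from increasing during a short waiting time. Multiplicity one thus
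passes from each scale to the next, up to the end-time, without a monotonicity
formula.

The crude inequality does not bound the excess by the square of the height, so
the blow-up of \cite{KT,ST} has to be replaced. With $\Lambda'=\lambda$, the
signed distance from the boundary plus $\Lambda(t)$ is supercaloric outside $E_t$
and subcaloric inside. This linear statement has no error term, which is why
$\lambda\in L^2$ is enough. Using only that the excess tends to zero, we show
that the inner and outer distance functions have the same blow-up limit, which
must then be caloric. The mean value inequality looks only backward in time, and
it supplies the one-sided bound at the end-time.

Several devices are borrowed. Distance functions were used to improve flatness by
Caffarelli and C\'ordoba \cite{CC}, and to describe mean curvature flow in
\cite{ES,So}. Subtracting $\Lambda$ from the height comes from \cite{AJJ}. For
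other non-variational proofs of flatness decay, see \cite{Sa,DGS,AJJ}.

Section~\ref{s:main} states the main theorem and deduces
Theorems~\ref{main1}--\ref{main3} from it. Section~\ref{s:energy} contains the
energy estimates, and Section~\ref{s:dist} studies the distance functions. The
blow-up is carried out in Section~\ref{s:blow}, and the proof is completed in
Section~\ref{s:proof}. The appendix supplies the description of the flow at large
times that Theorem~\ref{main3} requires.

\section{Assumptions and main results}\label{s:main}

\subsection{Notation}
We write $X=(x,t)$ for points of space-time,
$Q_r(X)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0,0)$. The parabolic distance is
$|X-X'|_P=\max\{|x-x'|,|t-t'|^{1/2}\}$. The ball $B^n_r\subset\R^n$ has volume
$\omega_nr^n$. For a set $F$, $\sd_F$ is the signed distance from $\partial F$,
negative in $F$. Balls have positive mean curvature. Unless indicated otherwise,
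the constants $c,C>0$ depend only on $n$, $|E_0|$ and $P(E_0)$. We use \cite{Ma}
for sets of finite perimeter and \cite{Si} for varifolds.

\subsection{Definition of flat flow}
We use the scheme of \cite{J}, as do \cite{JMOS,AJJ}. Let $E_0$ be a bounded open
set of finite perimeter and volume $m>0$. Given a small $h>0$, let $E_k$,
$k\geq1$, minimize
\[
J_k(F):=P(F)+\frac1h\int_F\sd_{E_{k-1}}\,dx\qquad\text{among sets with }|F|=m .
\]
Set $E^h_t:=E_k$ for $t\in[kh,(k+1)h)$. A \emph{volume-preserving flat flow} is a
family $\{E_t\}$ such that $E^h_t\to E_t$ in $L^1$ for a.e.\ $t$, along some
sequence $h\to0$.

Let $\mu_k:=\Ha^n\lfloor_{\partial^*E_k}$. We recall the following facts from
\cite[Propositions 2.2, 3.1, 3.2 and Lemma 4.3]{J}. The sets $E^h_t$ are
uniformly bounded on bounded time intervals. Each $E_k$, $k\geq1$, is open and
almost minimizes the perimeter. Its reduced boundary is of class $C^2$ and
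relatively open in $\partial E_k$. Its generalized mean curvature $H_k$ satisfies,
for a constant $\lambda_k$,
\begin{equation}\label{EL}
v_k:=\sd_{E_{k-1}}/h=\lambda_k-H_k\quad\text{on }\partial^*E_k,\qquad
|\sd_{E_{k-1}}|\leq C\sqrt h\quad\text{on }\partial E_k .
\end{equation}
For $x\in\partial E_k$ and $\rho\leq\sqrt h$,
\begin{equation}\label{dens}
\min\{|E_k\cap B_\rho(x)|,|B_\rho(x)\setminus E_k|\}\geq c\rho^{n+1},\qquad
c\rho^n\leq\mu_k(B_\rho(x))\leq C\rho^n .
\end{equation}
These estimates extend to $\rho\leq C\sqrt h$ with other constants.

For $t\in[kh,(k+1)h)$ put $\mu^h_t:=\mu_k$ and
$\Lambda^h(t):=\sum_{i=2}^kh\lambda_i$. In Section~\ref{s:energy} we show that,
along a subsequence, $E^h_t\to E_t$ and $\mu^h_t\rightharpoonup\mu_t$ for
\emph{every} $t>0$, and $\Lambda^h\to\Lambda\in H^1_{\rm loc}$ locally uniformly.
We fix any such subsequence and set
\[
\lambda:=\Lambda',\quad p(t):=\mu_t(\R^{n+1}),\quad\sigma:=\mu_t\,dt,\quad
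K:=\spt\sigma,\quad\gamma(s,t):=t-s+p(s)-p(t).
\]
We write $\chi(x,t)$ for the characteristic function of $E_t$.

\subsection{Assumptions}
The regularity proof uses only the four properties below. In
Sections~\ref{s:energy} and~\ref{s:dist} we prove that every volume-preserving
flat flow has them.

\smallskip
(A1) The complement of $K$ in $\{t>0\}$ is the disjoint union of two open sets
$\Omega^-$ and $\Omega^+$. For every $t$, $\chi(\cdot,t)=1$ a.e.\ on $\Omega^-_t$
and $\chi(\cdot,t)=0$ a.e.\ on $\Omega^+_t$. Moreover
$\mu_t\geq\Ha^n\lfloor_{\partial^*E_t}$ and $\spt\mu_t\subset K_t$. For a.e.\ $t$,
$\mu_t$ is the weight of an integral varifold with generalized mean curvature
$H\in L^2(\mu_t)$.

\smallskip
(A2) If $0<s<t\leq s+1$ and $\psi\in C^1_c(\R^{n+1};[0,1])$ has
$|\nabla\psi|\leq L$, then $\int_s^t\lambda^2\leq C\gamma(s,t)$ and
\begin{multline*}
\mu_t(\psi^2)+c\int_s^t\!\!\int\psi^2|H|^2\,d\mu_\tau d\tau
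+cL\int_{\R^{n+1}\times(s,t)}\psi\,d|\partial_t\chi|\\
\leq e^{C\gamma(s,t)}\Big(\mu_s(\psi^2)+CL^2\int_s^t\mu_\tau(\spt\psi)\,d\tau\Big).
\end{multline*}

(A3) If $X=(x,t)\in K$ and $r\leq\min\{1,\sqrt t/2\}$, then
$\sigma(Q_r(X))\geq cr^{n+2}$.

\smallskip
(A4) Let $d^\pm(x,t):=\dist(x,\R^{n+1}\setminus\Omega^\pm_t)$. Then
$d^\pm\pm\Lambda$ is supercaloric in $\Omega^\pm$.

\smallskip
Here \emph{supercaloric} means a lower semicontinuous viscosity supersolution of
the heat equation. Such a function is also a distributional supersolution and
satisfies the mean value inequality on heat balls; see \cite{Wa}. Properties
(A1)--(A4) are preserved when a cylinder $Q_r(X)$ with $r\leq1$ is dilated to
$Q_1$, provided $\Lambda$ is rescaled as a length and the values of $\gamma$ are
left unchanged.

\subsection{Main results}
\begin{definition}\label{good}
Let $X_0=(x_0,t_0)$ and $r\leq\min\{1,\sqrt{t_0}/3\}$. For a unit vector $e$, put
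$z(x,t):=(x-x_0)\cdot e-\Lambda(t)+\Lambda(t_0)$. The flow is
\emph{$\delta$-flat} in $Q_r(X_0)$ in direction $e$ if
\[
Q_r(X_0)\cap\{z>\delta r\}\subset\Omega^+,\qquad
Q_r(X_0)\cap\{z<-\delta r\}\subset\Omega^- .
\]
The cylinder is \emph{$\eps$-good}, with height $\delta$ and direction $e$, if in
addition
\[
0<\delta\leq\eps,\qquad\sigma(Q_r(X_0))\leq\tfrac32\omega_nr^{n+2},\qquad
\gamma(t_0-r^2,t_0-)\leq\eps .
\]
\end{definition}

Put $\sd:=d^+-d^-$, and let $\pi(x,t)$ be the point of $K_t$ nearest to $x$.

\begin{theorem}\label{main}
There exist $\eps_1>0$ and constants $C_\ell$, depending only on $n$, $|E_0|$,
$P(E_0)$ (and $\ell$), with the following property. Let $Q_r(X_0)$ be
$\eps_1$-good with height $\delta$ and direction $e$. Then in $Q_{r/64}(X_0)$ all
spatial derivatives of $\sd$ exist and are continuous, and
\begin{equation}\label{est}
|\nabla\sd-e|+r^{\ell-1}|\nabla^\ell\sd|\leq C_\ell\,\delta\qquad(\ell\geq2).
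\end{equation}
The function $\sd+\Lambda$ is $C^1$ there, with
\begin{equation}\label{motion}
\partial_t(\sd+\Lambda)=H\circ\pi .
\end{equation}
Moreover, $\mu_t=\Ha^n\lfloor_{K_t}$ in $B_{r/64}(x_0)$ for a.e.\
$t\in(t_0-(r/64)^2,t_0)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{main1}}
We have $\gamma(t_0-r^2,t_0-)\leq2\eps_0$. By (A2),
$|\Lambda(t)-\Lambda(t_0)|\leq Cr\eps_0^{1/2}$ for $t\in(t_0-r^2,t_0]$. Hence
$Q_r(X_0)$ is $C\eps_0^{1/2}$-good, and Theorem~\ref{main} applies if $\eps_0$ is
small. Since $V=-\partial_t\sd$ on $K$, \eqref{motion} gives \eqref{law} whenever
$\Lambda$ is differentiable.\qed

\subsection{Proof of Theorem~\ref{main2}}
Let $P_r(X)$ be the closed ball for the parabolic distance. If $\beta$ is a Radon
measure and $B$ is a Borel set, then
\begin{equation}\label{cover}
\limsup_{r\to0}\frac{\beta(P_r(X))}{2\omega_nr^{n+2}}>\tau\ \text{ for all }X\in B
\quad\Longrightarrow\quad\tau\int\Ha^n(B_t)\,dt\leq\beta(B).
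\end{equation}
To see this, take an open $U\supset B$ with $\beta(U)<\infty$, and $\eta>0$.
Vitali's lemma gives disjoint balls $P_i=P_{r_i}(X_i)\subset U$ with $r_i<\eta$
and $\beta(P_i)>2\tau\omega_nr_i^{n+2}$, such that
$B\subset\bigcup_{i\leq k}P_i\cup\bigcup_{i>k}P_{5r_i}(X_i)$ for every $k$.
Letting $k\to\infty$, we get
$\int\Ha^n_{10\eta}(B_t)\,dt\leq\sum2\omega_nr_i^{n+2}\leq\beta(U)/\tau$. This
proves \eqref{cover}.

Let $\mathcal U$ be the set of $(x,t)$ such that $x\in\partial^*E_t$ and $\mu_t$
has density one at $x$. By (A1), $\sigma(B)=\int\Ha^n(B_t)\,dt$ for
$B\subset\mathcal U$. Apply \eqref{cover} to bounded subsets of $\mathcal U$,
first with $\beta=\sigma$ and $\tau>1$, then with $\beta=|\partial_t\chi|$ and
$\tau\to\infty$. We find that $\sigma$-a.e.\ $X=(x,t)\in\mathcal U$ satisfies
\begin{equation}\label{ae}
\limsup_{r\to0}\frac{\sigma(P_r(X))}{2\omega_nr^{n+2}}\leq1,\qquad
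|\partial_t\chi|(P_r(X))=O(r^{n+2}).
\end{equation}
We may also assume that $p$ is continuous at $t$.

Dilate about $X$ by the factor $1/r$ and let $r\to0$. The slice at time zero
converges to a half-space, bounded by a hyperplane $T$. The rescaled measure
$|\partial_t\chi|$ has mass $O(r)$ in $P_2$, so all slices converge to the same
half-space in $B_2$. By (A1) and lower semicontinuity, any limit of the rescaled
measures $\sigma$ is at least $\Ha^n\lfloor_T\,dt$ inside $P_2$. By \eqref{ae} it
equals this measure. By (A3), the rescaled sets $K$ approach $T\times\R$ locally
inside $P_2$. Thus, for small $r$, Theorem~\ref{main1} applies in
$Q_r(x,t+\frac12(r/64)^2)$, and $X$ is regular. This proves the first assertion.

By (A3) and \eqref{cover}, a $\sigma$-null subset $B$ of $K$ has $\Ha^n(B_t)=0$
for a.e.\ $t$. Hence, for a.e.\ $t$, the density $\vartheta$ of $\mu_t$ is a
positive integer $\Ha^n$-a.e.\ on $K_t$. Also,
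$\vartheta-\mathbf 1_{\partial^*E_t}\geq1$ holds $\Ha^n$-a.e.\ on
$\mathrm{Sing}_t$. Integrating over $K_t$ gives the second assertion.\qed

\subsection{Proof of Theorem~\ref{main3}}
Let $F(t)$ be the unions of $N$ balls of radius $R$ given by
Proposition~\ref{limit}, and let $p_\infty=\lim p(t)$. Since
$P(E_t)\to p_\infty=N^{1/(n+1)}P(B_\varrho)$, the first hypothesis forces $N=1$.
It is therefore a special case of the second.

Under the second hypothesis there are $\rho_0,\eta>0$ with this property: if $j$
is large, $t\geq t_j$ and $|E_t\triangle E_{t_j}|\leq\eta$, then the balls of
$F(t)$ are at mutual distance at least $\rho_0$. Let $[t_j,T)$ be the maximal
interval on which $|E_t\triangle E_{t_j}|<\eta$.

Fix $r$ small in terms of $\rho_0$, $R$ and $\eps_0$. By
Proposition~\ref{limit}, for large $j$ Theorem~\ref{main1} applies in $Q_r(x,t)$
for all $t\in[t_j,T)$ and $x\in\partial F(t)$. Thus $K_t$ is a smooth graph over
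$\partial F(t)$ with uniform $C^\ell$ bounds, and by interpolation its $C^1$ norm
is as small as we wish. Since the volume is constant, \eqref{law} shows that
$\lambda$ is the average of $H$. So $\lambda$ is continuous, and differentiating
\eqref{motion} repeatedly shows that the flow is smooth in time as well. By
Theorem~\ref{main}, $P(E_t)=p(t)$ for a.e.\ $t\in[t_j,T)$. Therefore
$u(t):=P(E_t)-p_\infty$ is non-negative, and $u'=-\|V\|_{L^2}^2$.

We recall \cite[Theorem 1.3]{MPS}. If $G$ is bounded by the graph of a
$C^1$-small function $f\in H^2$ over the sphere with the same volume and
barycenter, then $\|f\|_{H^1}\leq C\|H-\overline H\|_{L^2}$, where $\overline H$
is the average of $H$. Expanding area and volume, the perimeter of $G$ exceeds
that of this ball by at most $C\|f\|_{H^1}^2$. Apply this to each component of
$E_t$. By concavity, $N$ balls of total volume $m$ have perimeter at most
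$p_\infty$. Hence $u\leq C\|V\|_{L^2}^2$, with a constant independent of $j$.

It follows that $u'\leq-cu$, and that $\|V\|_{L^2}\leq-C(u^{1/2})'$ where $u>0$.
If $u$ vanishes, so does $V$ from then on. Thus
$|E_t\triangle E_s|\leq Cu(s)^{1/2}$ for $t_j\leq s\leq t<T$. As $u(t_j)\to0$,
this gives $T=\infty$ for large $j$. So $E_t$ converges exponentially fast in
$L^1$ to a union of $N$ separated balls. Interpolation with the uniform $C^\ell$
bounds completes the proof.\qed

\section{Energy estimates}\label{s:energy}

The goal of this section is the following counterpart of
\cite[Theorem 3.1]{ST}.

\begin{theorem}\label{energy}
For every $\eta>0$ there is $\eps>0$ such that, if $Q_r(X_0)$ is $\eps$-good, then
\[
\mu_t(B_\rho(x))\leq\omega_n\rho^n+\eta r^n\qquad\text{whenever }
B_\rho(x)\subset B_{r/2}(x_0)\text{ and }t\in[t_0-r^2/4,t_0).
\]
\end{theorem}

We first establish (A1)--(A3). For $k\geq2$ set
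\[
G_k:=E_k\triangle E_{k-1},\quad d_k:=|\sd_{E_{k-1}}|,\quad
D_k:=\frac1h\int_{G_k}d_k\,dx,\quad g_k:=1+(D_k/h)^{1/2}.
\]
Since $J_k(E_k)\leq J_k(E_{k-1})$, we have $D_k\leq P(E_{k-1})-P(E_k)$, and so
\begin{equation}\label{gsum}
hg_k^2\leq2h+2(P(E_{k-1})-P(E_k))\leq C .
\end{equation}

\begin{proposition}\label{discrete}
Let $k\geq2$. Then $d_k\leq C\sqrt h$ on $G_k$, and
\begin{equation}\label{global}
|G_k|\leq C(hD_k)^{1/2},\qquad\|v_k\|_{L^2(\mu_k)}^2\leq CD_k/h,\qquad
|\lambda_k|\leq Cg_k .
\end{equation}
For $\varphi\in C^1(\R^{n+1};[0,1])$,
\begin{equation}\label{cut}
\mu_k(\varphi)+\frac1h\int_{G_k}\varphi d_k\,dx\leq
\mu_{k-1}(\varphi)+C\int_{G_k}(|\nabla\varphi|+g_k\varphi)\,dx .
\end{equation}
If $\psi$ is as in {\rm(A2)} and $\cN$ is the closed $C\sqrt h$-neighborhood of
$\spt\psi$, then
\begin{equation}\label{LE}
\mu_k(\psi^2)+ch\int\psi^2H_k^2\,d\mu_k+cL\int_{G_k}\psi\,dx\leq
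(1+Chg_k^2)\mu_{k-1}(\psi^2)+ChL^2\mu_{k-1}(\cN).
\end{equation}
\end{proposition}

\begin{proof}
We omit the index $k$ on $G,d,D,g$.

\emph{Step one: restoring the volume.} The relative isoperimetric inequality on
a grid of cubes gives a unit ball $B$ with $|E_k\cap B|\geq c$. Let $Y$ be the
gradient of the Newtonian potential of a standard bump function, so that
$\dv Y\geq\mathbf 1_B$ and $\|Y\|_{C^2}\leq C$. Testing \eqref{EL} with $Y$ gives
\begin{equation}\label{lam}
|\lambda_k|\leq C(1+\|v_k\|_{L^1(\mu_k)}).
\end{equation}
Let $\Phi_\tau$ be the flow of $Y$. Let $F$ be a bounded set with
$|F\triangle E_k|$ smaller than a suitable constant, and put $b:=||F|-m|$. Since
$\frac d{d\tau}|\Phi_\tau F|\geq c$ for small $|\tau|$, there is $|\tau|\leq Cb$
with $|\Phi_\tau F|=m$. We have $P(\Phi_\tau F)\leq(1+Cb)P(F)$. The derivative of
$\int_{\Phi_s F}\sd_{E_{k-1}}$ is bounded by $C\int_{\partial^*F}(d+b)\,d\Ha^n$
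for $|s|\leq|\tau|$. Minimality therefore yields
\begin{equation}\label{fix}
J_k(E_k)\leq J_k(F)+Cb\Big(P(F)+\frac1h\int_{\partial^*F}(d+b)\,d\Ha^n\Big).
\end{equation}

Suppose that $x\in G$ and $d(x)=M\sqrt h$ with $M$ large. By \eqref{EL}, the ball
$B_{\sqrt h}(x)$ meets neither $\partial E_k$ nor $\partial E_{k-1}$, so it lies in
$G$. Apply \eqref{fix} to $F=E_k\triangle B_{\sqrt h}(x)$. This gives
$cMh^{n/2}\leq Ch^{n/2}+CMh^n$. Hence $M\leq C$ for small $h$.

\emph{Step two: estimates on cubes.} These are local forms of estimates in
\cite{LS}. Tile $\R^{n+1}$ by cubes $I$ of side $\sqrt h$, and let $I^*$ be the
concentric cube enlarged by a large fixed factor. By \eqref{dens} and Vitali's
lemma, $|G\cap I\cap\{d\leq\ell\}|\leq C\ell\mu_{k-1}(I^*)$ for all $\ell>0$. The
rest of $G\cap I$ has measure at most $\ell^{-1}\int_{G\cap I}d$. Optimizing in
$\ell$,
\begin{equation}\label{cube1}
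|G\cap I|^2\leq C\mu_{k-1}(I^*)\int_{G\cap I}d\,dx,\qquad
|G\cap I|\leq C\sqrt h\,\mu_{k-1}(I^*).
\end{equation}
If $x\in\partial E_k$ and $\rho<d(x)\leq2\rho$, then $\rho/2\leq d\leq3\rho$ on
$B_{\rho/2}(x)$. By \eqref{dens},
$\int_{G\cap B_{\rho/2}(x)}d\geq c\rho^{n+2}\geq c\rho^2\mu_k(B_{3\rho}(x))$. We
apply Vitali's lemma for each dyadic $\rho$ and sum, obtaining
\begin{equation}\label{cube2}
\int_Id^2\,d\mu_k\leq C\int_{G\cap I^*}d\,dx .
\end{equation}
Summing \eqref{cube1} and \eqref{cube2} over $I$ and using \eqref{lam} proves
\eqref{global}. In particular, $|G|\leq C\sqrt h$ and $|G|\leq Chg$.

\emph{Step three: cutting and pasting.} For $s\in(0,1)$ let
\[
F_s:=(E_{k-1}\cap\{\varphi>s\})\cup(E_k\cap\{\varphi\leq s\}),\quad
a(s):=\Ha^n(G\cap\{\varphi=s\}),\quad b(s):=|G\cap\{\varphi>s\}| .
\]
For a.e.\ $s$ we have $P(F_s)\leq C+a(s)$ and
\[
J_k(F_s)-J_k(E_k)\leq\mu_{k-1}(\{\varphi>s\})-\mu_k(\{\varphi>s\})+a(s)
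-\frac1h\int_{G\cap\{\varphi>s\}}d\,dx .
\]
Since $d=0$ on $\partial E_{k-1}$, we also have
$\int_{\partial^*F_s}d\leq Chg+C\sqrt h\,a(s)$. The volume defect of $F_s$ is at
most $b(s)\leq C\min\{\sqrt h,hg\}$. So the error term in \eqref{fix} is at most
$C(a(s)+gb(s))$. Integrating in $s$ and using the coarea formula gives
\eqref{cut}.

\emph{Step four.} Let $\psi_I:=\min_I\psi$. On $I^*$ we have
$|\psi-\psi_I|\leq CL\sqrt h$, and $g\sqrt h\leq C$. Hence
$\psi(L+g\psi)\leq C(\psi_I+L\sqrt h)(L+g\psi_I)$ on $I$. By \eqref{cube1} and
Young's inequality, for any $\kappa>0$,
\[
\int_{G\cap I}\psi(L+g\psi)\,dx\leq\frac\kappa h\int_{G\cap I}\psi^2d\,dx
+C_\kappa h(L+g\psi_I)^2\mu_{k-1}(I^*).
\]
Note that $(L+g\psi_I)^2\leq C(L^2+g^2\psi^2)$ on $I^*$. Sum over the cubes
meeting $\spt\psi$, and use \eqref{cut} with $\varphi=\psi^2$. For small $\kappa$
we obtain
\begin{equation}\label{LE0}
\mu_k(\psi^2)+\frac1{2h}\int_G\psi^2d\,dx+L\int_G\psi\,dx\leq
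(1+Chg^2)\mu_{k-1}(\psi^2)+ChL^2\mu_{k-1}(\cN).
\end{equation}
Finally, $H_k^2\leq2d^2/h^2+Cg^2$. So \eqref{cube2} and \eqref{cube1} give
\[
h\int\psi^2H_k^2\,d\mu_k\leq\frac Ch\int_G\psi^2d\,dx+ChL^2\mu_{k-1}(\cN)
+Chg^2\mu_k(\psi^2).
\]
Bound the last term by \eqref{LE0}, recalling that $hg^2\leq C$. Adding a small
multiple of the result to \eqref{LE0} proves \eqref{LE}.
\end{proof}

The next statement is a discrete form of Brakke's clearing-out lemma. We prove it
by De Giorgi's iteration.

\begin{proposition}\label{clear}
If $x\in\partial E_k$, $C\sqrt h\leq r\leq1$ and $kh\geq r^2+2h$, then
\[
\sum_{0\leq(k-l)h<r^2}h\,\mu_l(B_r(x))\geq cr^{n+2}.
\]
\end{proposition}

\begin{proof}
Rescale so that $r=1$. Inequality \eqref{LE} keeps its form, and the sum of
$hg_l^2$ over the relevant steps is at most $C$ by \eqref{gsum}. Put
\[
r_i:=\tfrac12+2^{-i-1},\qquad B^i:=B_{r_i}(x),\qquad
\mathcal I_i:=\{l:0\leq(k-l)h<r_i^2\},\qquad
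a_i:=\sum_{l\in\mathcal I_i}h\mu_l(B^i).
\]
Suppose that $2^{-i}\geq C\sqrt h$. Take $\psi=1$ on $B^{i+1}$, with
$L\leq C2^i$ and $\cN\subset B^i$. Some
$l\in\mathcal I_i\setminus\mathcal I_{i+1}$ has $\mu_l(B^i)\leq C2^ia_i$.
Iterating \eqref{LE} from this index gives
\[
\max_{l\in\mathcal I_{i+1}}\mu_l(B^{i+1})+
\sum_{l\in\mathcal I_{i+1}}h\int_{B^{i+1}}H_l^2\,d\mu_l\leq C4^ia_i .
\]
The Michael--Simon inequality \cite[Theorem 18.6]{Si}, applied to a cut-off
function, gives
\[
\mu_l(B^{i+2})^{\frac{n-1}n}\leq C2^i\mu_l(B^{i+1})+C\int_{B^{i+1}}H_l^2\,d\mu_l .
\]
Multiply by $h\mu_l(B^{i+2})^{1/n}$ and sum over $l$. We get
$a_{i+2}\leq C_*^{i+1}a_i^{1+1/n}$ for a constant $C_*>1$.

Let $\kappa:=\min\{C_*^{-2n},4^{-n-2}\}$. If $C_*a_0^{1/n}>\kappa$, we are done.
Otherwise, by induction, $a_{2j}\leq\kappa^ja_0$ up to an index $j$ with $4^{-j}$
comparable to $\sqrt h$. At that index \eqref{dens} gives
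$a_{2j}\geq h\mu_k(B_{1/2}(x))\geq c4^{-j(n+2)}$. Hence $a_0\geq c$.
\end{proof}

\begin{proof}[Proof of {\rm(A1)--(A3)}]
By \eqref{gsum} and \eqref{global}, the sums $\sum g_k|G_k|$ and
$\sum h\lambda_k^2$ are bounded on bounded time intervals. By \eqref{cut}, the
functions $t\mapsto\mu^h_t(\varphi)$ have uniformly bounded variation there. By
\eqref{global}, the sets $E^h_t$ are $\frac12$-H\"older in time in $L^1$, up to an
error $C\sqrt h$. Helly's theorem and a diagonal argument give the subsequence
announced in Section~\ref{s:main}. In the limit, for $0<t-s\leq4$ and
$\varphi\in C^1(\R^{n+1};[0,1])$,
\begin{equation}\label{static}
|E_t\triangle E_s|\leq C(p(s)-p(t))^{1/2},\qquad
\mu_t(\varphi)\leq\mu_s(\varphi)+C\|\varphi\|_{C^1}(p(s)-p(t))^{1/2}.
\end{equation}

We have $\int H_k^2\,d\mu_k\leq Cg_k^2$. By Fatou's lemma and Allard's compactness
theorem \cite{Al}, for a.e.\ $t$ the measure $\mu_t$ is the weight of an integral
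varifold with $H\in L^2$. This varifold is determined by $\mu_t$, so
$\int\psi^2|H|^2d\mu_t$ is at most the lower limit of its discrete counterparts.
Iterating \eqref{LE} and letting $h\to0$ now gives (A2).

By Proposition~\ref{clear}, every limit of points
$(x_h,t_h)$ with $x_h\in\partial E^h_{t_h}$ satisfies the bound in (A3) if its
time is positive, and so it belongs to $K$. Conversely, every point of $K$ is
such a limit. This proves (A3).

Consider a closed cylinder disjoint from $K$. For small $h$ it meets no discrete
boundary. Since $G_k$ lies within $C\sqrt h$ of $\partial E_{k-1}$, a slightly
smaller cylinder lies entirely inside or entirely outside the discrete flow. By
$L^1$ convergence, the alternative is the same for all small $h$. This defines
$\Omega^\mp$. Lower semicontinuity of the perimeter gives the rest of (A1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{energy}]
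Suppose that the claim fails for a sequence of $(1/j)$-good cylinders. Normalize
them to $Q_1$, with $e=e_{n+1}$, and let $T=\{x_{n+1}=0\}$. Averaging (A2) in $s$
and using $\sigma^j(Q_1)\leq\frac32\omega_n$, we get, for each $\rho<1$,
\begin{equation}\label{bounds}
\sup_{-\rho^2<t<0}\mu^j_t(B_\rho)+\int_{Q_\rho}|H|^2\,d\sigma^j
+|\partial_t\chi^j|(Q_\rho)\leq C(\rho).
\end{equation}
By (A2) and Helly's theorem we may assume that
$\mu^j_t\rightharpoonup\mu_t$ in $B_1$ for every $t\in(-1,0)$. The limit is
supported in $T$.

For a.e.\ $t$, Fatou's lemma and Allard's theorem show that $\mu_t$ is the weight
of an integral varifold in $T$ with locally square integrable mean curvature. Its
multiplicity is integer-valued and belongs to $W^{1,1}_{\rm loc}$. So it is a
constant $q(t)$, and $q(t)\geq1$ because the two phases lie on opposite sides of
$T$.

Passing to the limit in (A2) gives $q(t)\leq q(s)+C(\rho)(t-s)$ for a.e.\
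$-\rho^2<s<t<0$. As $q$ takes integer values, it is non-increasing. Since
$\int_{-1}^0q\leq\frac32$, we conclude that $q(t)=1$ for a.e.\ $t>-\frac12$.

Let $B_{\rho_j}(x_j)$ and $t_j$ violate the claim. We may assume that
$(x_j,\rho_j,t_j)\to(x,\rho,t_*)$. Choose $\psi$ supported in $B_{3/4}$, equal to
$1$ near $\overline B_\rho(x)$, with
$\int_T\psi^2\,d\Ha^n<\omega_n\rho^n+\eta/2$. For a waiting time
$\tau<\frac18$, pick $s\in(t_*-2\tau,t_*-\tau)$ with $q(s)=1$. By (A2) and
\eqref{bounds},
\[
\omega_n\rho^n+\eta\leq\limsup_j\mu^j_{t_j}(\psi^2)\leq\mu_s(\psi^2)+C(\psi)\tau
\leq\omega_n\rho^n+\eta/2+C(\psi)\tau .
\]
This is false for small $\tau$.
\end{proof}

\section{Approximation by distance functions}\label{s:dist}

\begin{proposition}
Every volume-preserving flat flow satisfies {\rm(A4)}.
\end{proposition}

\begin{proof}
We treat $d^+$. For $d^-$, pass to complements and change the sign of $\lambda$.
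Let $u_k:=\sd_{E_k}+\Lambda^h(kh)$. By the description of $K$ and $\Omega^\pm$ in
the proof of (A1)--(A3), $d^++\Lambda$ is the lower limit in $\Omega^+$ of
$u_k(x_h)$ as $h\to0$ and $(x_h,kh)\to(x,t)$.

Let $\phi$ be smooth, and let $d^++\Lambda-\phi$ have a strict local minimum at a
point of $\Omega^+$. Along a subsequence, $u_k(x)-\phi(x,kh)$ has local minima
$(x_h,kh)$ converging to that point, with $x_h\notin\overline{E_k}$. Let $y$ be a
point of $\partial E_k$ nearest to $x_h$, and write $x_h=y+\rho\nu$ with
$|\nu|=1$. An exterior ball touches $E_k$ at $y$. Hence every tangent cone at $y$
is a half-space, $y\in\partial^*E_k$, and $\nu$ is the outer normal.

Write $\phi$ for $\phi(\cdot,kh)$. Since $\sd_{E_k}\leq|\cdot-y|$ with equality at
$x_h$, we have $\nabla\phi(x_h)=\nu$ and $\partial_\nu^2\phi(x_h)\leq0$. Since
$\sd_{E_k}\leq\rho$ on $\partial E_k+\rho\nu$, the function $\phi(\cdot+\rho\nu)$
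restricted to $\partial E_k$ has a local maximum at $y$. Therefore
$\Delta\phi(x_h)\leq H_k(y)$.

Next, $\sd_{E_{k-1}}(x_h)\leq\sd_{E_{k-1}}(y)+\rho$. By \eqref{EL} and the minimum
property,
\[
H_k(y)\leq\frac{u_k(x_h)-u_{k-1}(x_h)}h\leq
\frac{\phi(x_h,kh)-\phi(x_h,(k-1)h)}h .
\]
In the limit we obtain $\Delta\phi\leq\partial_t\phi$.
\end{proof}

In the rest of this section and in the next, we consider a sequence of
$(1/j)$-good cylinders, with heights $\delta=\delta_j$. We normalize them to
$Q_1$, with $e=e_{n+1}$ and $\Lambda(0)=0$. The index $j$ is omitted, and $o(1)$
refers to $j\to\infty$. By (A2), $\|\lambda\|_{L^2(-1,0)}$ and $\sup|\Lambda|$ are
$o(1)$. We assume no relation between these quantities and $\delta$.

Write $x=(y,x_{n+1})$ and $z=x_{n+1}-\Lambda(t)$, and define
\[
W^+:=z-d^+\ \text{ on }Q_{1/3}\cap\{z>\delta\},\qquad
W^-:=z+d^-\ \text{ on }Q_{1/3}\cap\{z<-\delta\}.
\]
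By (A4), $W^+$ is subcaloric and $W^-$ is supercaloric. Flatness and the identity
$|\nabla d^\pm|=1$ give
\begin{equation}\label{W}
|W^\pm|\leq\delta,\qquad
\partial_{n+1}W^\pm=\tfrac12|\nabla W^\pm|^2\geq0\quad\text{a.e.}
\end{equation}
Let $x$ and $x'$ lie on the same vertical line, with $(x,t)\in Q_{1/3}$ and
$(x',t)$ in the domain of the function concerned. Since
$d^\pm(x',t)\leq|x'-x|$ when $(x,t)\notin\Omega^\pm$, we have
\begin{equation}\label{trap}
z(x,t)\leq W^+(x',t)\ \text{ if }(x,t)\notin\Omega^+,\qquad
z(x,t)\geq W^-(x',t)\ \text{ if }(x,t)\notin\Omega^- .
\end{equation}

Let $D:=B^n_{1/8}\times(-\frac1{64},0]$ and
$w^\pm(y,t):=W^\pm(y,\pm\frac18,t)$. Every vertical line over $D$ meets $K$ in the
slab $\{|z|\leq\delta\}$. So \eqref{W} and \eqref{trap} give
\begin{equation}\label{squeeze}
w^-\leq W^\pm\leq w^+\qquad\text{for }(y,t)\in D,\ |x_{n+1}|\leq\tfrac18 .
\end{equation}

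\begin{proposition}\label{jump}
$\int_D(w^+-w^-)\,dydt=o(\delta)$.
\end{proposition}

\begin{proof}
Fix $M\geq4$ and $\eta\in(0,1)$. Let $D':=B^n_{1/4}\times(-\frac1{16},0)$ and
$Z:=\{(y,t)\in D',\ |x_{n+1}|<\frac15\}$.

\emph{Step one: away from the slab.} Caccioppoli's inequality for the subcaloric
function $W^++\delta\in[0,2\delta]$ reads
\[
\iint\zeta^2|\nabla W^+|^2\leq C\delta^2\iint(|\nabla\zeta|^2+\zeta|\partial_t\zeta|).
\]
Take for $\zeta$ a fixed cut-off function for $Z$, not vanishing at $t=0$, times a
function of $z$ which rises from $0$ to $1$ on $[M\delta/2,M\delta]$. The
right-hand side is at most $C\delta^2(1+(M\delta)^{-1}+\int|\lambda|)$. The same
applies to $\delta-W^-$. Let $w^\pm_M(y,t)$ be the value of $W^\pm$ at
$z=\pm M\delta$. By \eqref{W},
\begin{equation}\label{far}
\int_D(w^+-w^+_M)+\int_D(w^-_M-w^-)\leq C(\delta^2+\delta/M).
\end{equation}

\emph{Step two: the average height.} Let $\mathbf p(x,t):=(y,t)$. For a.e.\
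$(y,t)\in D'$, the number $\#(y,t)$ of points of $\partial^*E_t$ on the vertical
segment in $Z$ over $(y,t)$ is at least one. Hence
$\cE:=\mathbf p_\sharp(\sigma\lfloor_Z)-dydt$ is a non-negative measure on $D'$,
and $\cE\geq(\#-1)\,dydt$. By Theorem~\ref{energy}, $\cE(D')=o(1)$. Define
\[
f(y,t):=\int_{-1/5}^{1/5}\chi(y,s,t)\,ds-\tfrac15-\Lambda(t).
\]
Where $\#=1$, $f$ is the value of $z$ at the unique boundary point.

The horizontal part of the normal $\nu$ has length at most
$(2-2|\nu_{n+1}|)^{1/2}$. Therefore $|D_yf|(D')\leq C\cE(D')^{1/2}=o(1)$. By
\eqref{bounds}, $|D_tf|(D')\leq C$.

Put $\rho:=(M+2)\delta$. For $\xi=(y,t)\in D$ let
$C_\xi:=B^n_\rho(y)\times(t-\rho^2,t)$, let $f_\xi$ be the mean of $f$ on $C_\xi$,
and set
\[
\omega(\xi):=\frac1{|C_\xi|}\Big(\cE(C_\xi)+\frac1\delta\int_{C_\xi}|f-f_\xi|\Big).
\]
By Poincar\'e's inequality and Fubini's theorem,
\begin{equation}\label{omega}
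\int_D\omega\leq C\Big(\cE(D')+\frac\rho\delta|D_yf|(D')
+\frac{\rho^2}\delta|D_tf|(D')\Big)=o(1).
\end{equation}

\emph{Step three: near the slab.} Over $C_\xi$, the $\sigma$-mass of the set
$\{|z-f_\xi|\leq\eta\delta/2\}$ is at least the measure of
$C_\xi\cap\{\#=1,\ |f-f_\xi|\leq\eta\delta/2\}$. Subtracting this from the total
mass $|C_\xi|+\cE(C_\xi)$, we find
\[
\sigma\big(Z\cap\mathbf p^{-1}(C_\xi)\cap\{|z-f_\xi|>\eta\delta/2\}\big)
\leq\frac4\eta\,\omega(\xi)\,|C_\xi| .
\]

Suppose that $X'=(y',x'_{n+1},t)\in K\cap Q_{1/2}$ has $|y'-y|\leq(M+1)\delta$ and
$|z(X')-f_\xi|>\eta\delta$. Since $\|\lambda\|_{L^2}\leq1$, we have
$|z-f_\xi|>\eta\delta/2$ on $Q_{\eta\delta/4}(X')$. By (A3) this cylinder has mass
at least $c(\eta\delta/4)^{n+2}$. Hence $\omega(\xi)\geq\kappa$, where
$\kappa=\kappa(M,\eta)>0$ does not depend on $j$.

So let $\omega(\xi)<\kappa$. The points over $\xi$ at height $z=\pm M\delta$ have
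their nearest points in $K_t$ within distance $(M+1)\delta$. These nearest points
therefore satisfy $|z-f_\xi|\leq\eta\delta$. It follows that
$w^+_M(\xi)\leq f_\xi+\eta\delta$ and $w^-_M(\xi)\geq f_\xi-\eta\delta$.

At all other $\xi$ we have $w^+_M-w^-_M\leq2\delta$, and by \eqref{omega} these
points have measure $o(1)$. Together with \eqref{far}, this gives
\[
\limsup_{j\to\infty}\frac1\delta\int_D(w^+-w^-)\leq C(\eta+1/M).
\]
Let $\eta\to0$ and $M\to\infty$.
\end{proof}

\section{Blow-up argument}\label{s:blow}

\begin{proposition}\label{decay}
There exist $\theta\in(0,\frac1{32})$, $\eps_2>0$ and $C$ with the following
property. If $X_0\in K$ and $Q_r(X_0)$ is $\eps_2$-good with height $\delta$ and
direction $e$, then $Q_{\theta r}(X_0)$ is $\eps_2$-good with height
$\theta^{3/4}\delta$ and a direction $e'$ such that $|e'-e|\leq C\delta$.
\end{proposition}

\begin{proof}
The constants $\theta$ and $C$ are fixed below and depend only on $n$. The
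condition on $\gamma$ passes to the smaller cylinder. So does the condition on
$\sigma$ when $\eps_2$ is small, by Theorem~\ref{energy} with
$\eta=\omega_n\theta^n/2$. If the flatness failed for every choice of $\eps_2$, we
would have a sequence of counterexamples as in Section~\ref{s:dist}.

By Proposition~\ref{jump}, along a subsequence $w^+/\delta$ and $w^-/\delta$ have
the same weak$^*$ limit $w$ in $L^\infty(D)$, and $|w|\leq1$. By \eqref{squeeze},
$W^+/\delta$ converges weakly$^*$ to $w(y,t)$ locally in $\{0<x_{n+1}<\frac18\}$
over $D$. Likewise, $W^-/\delta$ converges to $w(y,t)$ in
$\{-\frac18<x_{n+1}<0\}$. So $w$ is both a subsolution and a supersolution of the
heat equation in the sense of distributions. Thus $w$ is caloric in $D$, and
smooth up to $t=0$.

Let $k_0$ be the mean value kernel of a fixed small heat ball. It is a probability
density supported in the past of the origin. Let $X_j=(y_j,\frac1{16},t_j)$, where
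$|y_j|\leq\frac1{16}$, $-\frac1{256}\leq t_j\leq0$ and $(y_j,t_j)\to(y,t)$.
Translations are continuous in $L^1$, so
\[
\frac{W^+(X_j)}\delta\leq\int\frac{W^+(X_j+Y)}\delta\,k_0(Y)\,dY
\longrightarrow w(y,t).
\]
The end-time $t_j=0$ is allowed here. Hence $W^+(y,\frac1{16},t)\leq\delta(w(y,t)+o(1))$
uniformly in this range. The symmetric bound holds for $W^-$. By \eqref{trap},
\begin{equation}\label{unif}
z\leq\delta(w+o(1))\ \text{ on }Q_\theta\setminus\Omega^+,\qquad
z\geq\delta(w-o(1))\ \text{ on }Q_\theta\setminus\Omega^- .
\end{equation}

Since $(0,0)\in K$, we get $w(0,0)=0$. Interior estimates for the heat equation
show that $b:=\nabla w(0,0)$ satisfies $|b|\leq C(n)$ and
$|w-b\cdot y|\leq C(n)\theta^2$ on $Q_\theta$. Fix $\theta$ so that
$C(n)\theta^2\leq\frac12\theta^{7/4}$, and let $e'$ be the unit vector in the
direction of $(-\delta b,1)$. Then $|e'-e|\leq2C(n)\delta$ and
\[
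x\cdot e'-\Lambda(t)=z-\delta\,b\cdot y+O(\delta^2).
\]
By \eqref{unif}, for large $j$ the flow is $\theta^{3/4}\delta$-flat in $Q_\theta$
in direction $e'$. This is a contradiction.
\end{proof}

\section{Proof of the main results}\label{s:proof}

It remains to prove Theorem~\ref{main}. Normalize $Q_r(X_0)$ to $Q_1$, and put
$S:=\sd+\Lambda$.

\smallskip
\emph{Step one: $C^{1,3/4}$ regularity.} Let $X\in K\cap Q_{1/4}$. If $\eps_1$ is
small, Theorem~\ref{energy} shows that $Q_{1/4}(X)$ is $\eps_2$-good with height
$8\delta$. Iterating Proposition~\ref{decay}, we find a unit vector $e_X$ with
$|e_X-e|\leq C\delta$ such that
\begin{equation}\label{allscales}
\text{the flow is $C\delta\rho^{3/4}$-flat in $Q_\rho(X)$ in direction $e_X$, for
all }\rho\leq\tfrac14 .
\end{equation}
Take two such points, and compare \eqref{allscales} at a scale comparable to their
distance, on the earlier of the two time slices. This gives
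$|e_X-e_{X'}|\leq C\delta|X-X'|_P^{3/4}$.

It follows that $K_t\cap B_{1/4}$ is a $C^{1,3/4}$ graph with normal $e_X$, with
$\Omega_t^-$ below it and $\Omega_t^+$ above it. By \eqref{allscales}, the graph
depends continuously on $t$.

For a.e.\ $t$, $\mu_t$ has a positive integer density on this graph. The iteration
also gives $\sigma(Q_\rho(X))\leq\frac32\omega_n\rho^{n+2}$ for $\rho=\theta^i/4$.
By Lebesgue differentiation in graph coordinates, the density is less than $2$
a.e. So it equals $1$.

\smallskip
\emph{Step two: second order expansion.} Fix $X\in K\cap Q_{1/8}$. Choose
coordinates with $X=(0,0)$, $\Lambda(0)=0$ and $e_X=e_{n+1}$. Let
$W:=x_{n+1}-S$ and $\rho\leq\frac1{100}$. At a.e.\ point of $Q_{4\rho}$, the
gradient $\nabla\sd$ is the normal at a point of $K\cap Q_{10\rho}$. By Step one,
\[
0\leq\partial_{n+1}W=\tfrac12|\nabla\sd-e_{n+1}|^2\leq C\delta^2\rho^{3/2}
\qquad\text{in }Q_{4\rho}.
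\]
By \eqref{allscales}, $Q_\rho\pm3\rho e_{n+1}\subset\Omega^\pm$. So, by (A4),
$W(\cdot+3\rho e_{n+1})$ is subcaloric in $Q_\rho$ and $W(\cdot-3\rho e_{n+1})$ is
supercaloric there. Both differ from $W$ by at most $C\delta^2\rho^{5/2}$.

Let $U_\rho$ be caloric in $Q_\rho$ with the boundary values of $W$. The maximum
principle gives $|W-U_\rho|\leq C\delta^2\rho^{5/2}$ in $Q_\rho$. We also know from
\eqref{allscales} that $|W|\leq C\delta\rho^{7/4}$ in $Q_\rho$. Apply interior
estimates to $U_{1/100}$ and to the caloric functions $U_\rho-U_{\rho/2}$ for
$\rho=2^{-i}/100$, and sum. The second order Taylor polynomials of $U_\rho$ at the
origin converge to a caloric polynomial with no constant term and no term linear
in $x$. It approximates $W$ in $Q_\rho$ up to $C\delta\rho^{5/2}$.

In the original coordinates this means the following. For $X=(x,t)$ there is a
symmetric matrix $A_X$, with $|A_X|\leq C\delta$, such that for
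$X'=(x',t')\in Q_{1/100}(X)$
\begin{multline}\label{taylor}
S(X')=S(X)+e_X\cdot(x'-x)+\tfrac12A_X(x'-x)\cdot(x'-x)\\
+(t'-t)\tr A_X+O(\delta|X'-X|_P^{5/2}).
\end{multline}
Comparing the expansions at two points $X,X'\in K\cap Q_{1/8}$, we obtain
\begin{equation}\label{holder}
|A_{X'}-A_X|\leq C\delta|X'-X|_P^{1/2},\qquad
|e_{X'}-e_X-A_X(x'-x)|\leq C\delta|X'-X|_P^{3/2}.
\end{equation}
Thus $K_t\cap B_{1/8}$ is of class $C^{2,1/2}$, with $A_X=\nabla^2\sd(X)$,
$A_Xe_X=0$ and $\tr A_X=H(X)$. Its curvature is at most $C\delta$. Hence in
$Q_{1/32}$ the nearest point $\pi$ is unique, and $\nabla^2\sd=A(I+\sd A)^{-1}$,
with $A$ evaluated at $\pi$. In particular, the parabolic $C^{1/2}$ norm of
$\nabla^2\sd$ there is at most $C\delta$.

\smallskip
\emph{Step three: the equation.} Let $(x,t)\in Q_{1/32}$, $y:=\pi(x,t)$ and
$X:=(y,t)$. For small $\tau>0$, let $X'=(y+ue_X,t-\tau)$ be the point of $K$ on the
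normal line. Then $|u|\leq C\tau^{1/2}$. Since $A_Xe_X=0$, \eqref{taylor} and
\eqref{holder} give
\[
u=\Lambda(t-\tau)-\Lambda(t)+\tau H(X)+O(\tau^{5/4}),\qquad
|e_{X'}-e_X|=O(\tau^{3/4}).
\]
Expanding $\sd(\cdot,t-\tau)$ about the normal line through $X'$, we find
$\sd(x,t-\tau)=\sd(x,t)-u+O(\tau^{3/2})$. Therefore
\[
S(x,t)-S(x,t-\tau)=\tau H(X)+O(\tau^{5/4}).
\]
As $H\circ\pi$ is continuous, this proves \eqref{motion}.

We may rewrite \eqref{motion}, as in \cite{ES}, in the form
\[
\partial_tS=\tr\big[\nabla^2S\,(I-(S-\Lambda(t))\nabla^2S)^{-1}\big].
\]
This equation is uniformly parabolic because $|\nabla^2S|\leq C\delta$. Its
solution lies in $C^{2+1/2,\,1+1/4}$, and $\Lambda$ is $\frac12$-H\"older. So
interior Schauder estimates apply to spatial difference quotients, and then
inductively to all spatial derivatives. The right-hand side vanishes when
$\nabla^2S=0$. Hence every inhomogeneous term in the differentiated equations
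contains a derivative of $S$ of order at least two, already known to be
$O(\delta)$. Since also $|\nabla S-e|\leq C\delta$, we obtain \eqref{est} in
$Q_{1/64}$.\qed

\appendix

\section{The flow at large times}

For $n\leq2$, convergence to unions of balls up to translations was proved in
\cite{JN}. The argument below is a Heintze--Karcher argument in the manner of
\cite{MR,DM}. Property (A4) replaces the curvature bounds.

\begin{proposition}\label{limit}
Let $p_\infty:=\lim_{t\to\infty}p(t)$ and $R:=(n+1)m/p_\infty$. There are $N\geq1$
and sets $F(t)$, each a union of $N$ disjoint open balls of radius $R$ and of
total volume $m$, with the following property. As $t\to\infty$, uniformly for
$|s-t|\leq1$, the three quantities
\[
|E_s\triangle F(t)|,\qquad\dist_{\rm Haus}(K_s,\partial F(t)),\qquad
\sup_{\|\varphi\|_{C^1}\leq1}\Big|\mu_s(\varphi)-\int_{\partial F(t)}\varphi\,d\Ha^n\Big|
\]
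tend to zero. Moreover, $P(E_t)\to p_\infty$.
\end{proposition}

We use two results from geometric measure theory.
\begin{enumerate}
\item[(W)] \cite{Wh} Let integral varifolds converge with locally bounded first
variation, and let the associated mod $2$ chains be cycles. Then these chains
converge to the mod $2$ chain of the limit varifold.
\item[(V)] \cite[Theorem 3.1]{Vi} Let $G\subset\R^{n+1}$ be compact, with
countably $\Ha^n$-rectifiable boundary. Suppose that a finite measure
$\beta\ll\Ha^n$ satisfies $\beta(B_r(x))\geq cr^n$ for $x\in\partial G$ and $r<1$.
Then $s^{-1}|\{0<\dist(\cdot,G)<s\}|\to P(G)+2\Ha^n(\partial G\cap G^{(0)})$ as
$s\to0$. Here $G^{(a)}$ is the set of points where $G$ has density $a$.
\end{enumerate}

\begin{proof}
It is enough to prove the claim along a subsequence of any $t_j\to\infty$. Let
$I_j:=[t_j-2,t_j+1]$.

\emph{Step one: static limits.} By (A3) and the bound on $p$, the set
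$\bigcup_{t\in I_j}K_t$ is covered by a bounded number of balls of radius $2$.
Along a subsequence, it is therefore contained in finitely many balls
$B_{R_0}(x^a_j)$ whose mutual distances diverge, with $R_0$ fixed. So is $E_t$ for
$t\in I_j$.

Test \eqref{EL} with a vector field equal to $x-x_j^a$ near each of these balls.
For small $h$ this gives
$|nP(E_k)-(n+1)m\lambda_k|\leq C(R_0)(D_k/h)^{1/2}$. Consequently
\[
\|\lambda-n/R\|_{L^2(I_j)}\to0 .
\]

Fix $a$, translate $x^a_j$ to the origin and $t_j$ to $0$, and discard the other
clusters. Apply \eqref{static} to $\varphi$ and $1-\varphi$. Along a subsequence,
the measures $\mu_t$ converge, uniformly for $t\in[-2,1]$, to a measure $\mu$
independent of $t$. The sets $E_t$ converge in $L^1$ in the same way.

By (A3), $K_t\to\Sigma:=\spt\mu$ in the Hausdorff distance, uniformly for
$|t|\leq1$. Moreover $\mu(B_r(x))\geq cr^n$ for $x\in\Sigma$ and $r\leq1$. In
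particular $|\Sigma|=0$. The limit of the sets is a bounded open set $\Omega$,
which is a union of components of $\R^{n+1}\setminus\Sigma$. The functions $d^-$
converge uniformly to $d:=\dist(\cdot,\R^{n+1}\setminus\Omega)$. By (A4),
\begin{equation}\label{super}
-\Delta d\geq n/R\quad\text{in }\Omega\text{, in the viscosity sense.}
\end{equation}

By Fatou's lemma and a diagonal choice, $\mu$ and $\Omega$ are also limits of
discrete boundaries and sets with $\int H_k^2\,d\mu_k\leq C$. By Allard's theorem
and the lower density bound, $\Sigma$ is rectifiable and
$\mu=\vartheta\Ha^n\lfloor_\Sigma$ with $\vartheta$ a positive integer. By (W),
$\vartheta$ is odd exactly on $\partial^*\Omega$, up to null sets. Apply (V) to the
complement of $\Omega$ in a large closed ball. We get
\begin{equation}\label{mink}
P_+:=\lim_{s\to0}\frac{|\{0<d<s\}|}s
=P(\Omega)+2\Ha^n(\partial\Omega\cap\Omega^{(1)})\leq\mu(\R^{n+1}).
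\end{equation}

\emph{Step two: the Heintze--Karcher inequality.} The function $d$ is locally
semiconcave in $\Omega$. So at a.e.\ $x\in\Omega$ it is twice differentiable, with
gradient $\nu$ and Hessian $-A$, where $A\nu=0$ and $A\geq-1/d(x)$.

Let $0<s<d(x)$ and $x_s:=x-s\nu$. For small $\xi$, put $\xi':=(I+sA)^{-1}\xi$. Then
\[
d(x_s+\xi)\geq d(x+\xi')-s|\nu-A\xi'|
=d(x_s)+\nu\cdot\xi-\tfrac12A(I+sA)^{-1}\xi\cdot\xi+o(|\xi|^2).
\]
By \eqref{super} and the concavity of $\kappa\mapsto\kappa/(1+s\kappa)$,
\[
\frac nR\leq\tr A(I+sA)^{-1}\leq\frac{\tr A}{1+s\tr A/n}.
\]
Letting $s\to d(x)$, we find $d\leq R$. We also find $\Delta d\leq-n/(R-d)$ a.e.\
in $U:=\{0<d<R\}$, and hence in distributions, by semiconcavity.

Thus $Y:=-(1-d/R)^{-n}\nabla d$ has $\dv Y\geq0$ in $U$. Testing with functions of
$d$ and using the coarea formula, we see that
$\alpha(s):=(1-s/R)^{-n}P(\{d>s\})$ agrees a.e.\ with a non-increasing function.
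Its limit at $0$ is $P_+$. Therefore
\begin{equation}\label{HK}
|\Omega|=\int_0^R\alpha(s)(1-s/R)^n\,ds\leq\frac{R\,P_+}{n+1}
\leq\frac{R\,\mu(\R^{n+1})}{n+1}.
\end{equation}

\emph{Step three: equality.} Summed over the clusters, the two ends of \eqref{HK}
both equal $m$. So equality holds for each cluster, $\alpha$ is constant, and
$\dv Y=0$ in $U$.

It follows that $u:=\frac12(R-d)^2$ satisfies $\Delta u=n+1$ and $|\nabla u|^2=2u$
in $U$. Bochner's formula gives $|\nabla^2u|^2=n+1$, which forces $\nabla^2u=I$.
So on each component of $U$ we have $d=R-|x-x_*|$ for some point $x_*$. This
component is open and relatively closed in $B_R(x_*)\setminus\{x_*\}$, hence equal
to it.

Thus $\Omega$ is a union of disjoint balls of radius $R$. Equality in \eqref{mink}
gives $\mu=\Ha^n\lfloor_{\partial\Omega}$. The total number of balls is
$N=m/|B_R|$, which does not depend on the sequence. Finally, lower semicontinuity
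and $P(E_t)\leq p(t)$ give $P(E_{t_j})\to p_\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} W.~K. Allard, On the first variation of a varifold, Ann. of Math. 95
(1972).
\bibitem{ATW} F. Almgren, J.~E. Taylor, L. Wang, Curvature-driven flows: a
variational approach, SIAM J. Control Optim. 31 (1993).
\bibitem{AJJ} V. Arya, S. Jeon, V. Julin, Eventual regularity of the
volume-preserving mean curvature flow in three and two dimensions,
arXiv:2603.24091.
\bibitem{Br} K.~A. Brakke, \emph{The motion of a surface by its mean curvature},
Princeton Univ. Press, 1978.
\bibitem{CC} L.~A. Caffarelli, A. C\'ordoba, An elementary regularity theory of
minimal surfaces, Differential Integral Equations 6 (1993).
\bibitem{DeGS} D. De Gennaro, S. Stuvard, The Brakke-BV structure of flat flows,
arXiv:2610.15511.
\bibitem{DM} M.~G. Delgadino, F. Maggi, Alexandrov's theorem revisited, Anal. PDE
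12 (2019).
\bibitem{DGS} G. De Philippis, C. Gasparetto, F. Schulze, A short proof of
Allard's and Brakke's regularity theorems, Int. Math. Res. Not. (2024).
\bibitem{ES} L.~C. Evans, J. Spruck, Motion of level sets by mean curvature II,
Trans. Amer. Math. Soc. 330 (1992).
\bibitem{J} V. Julin, Flat flow solution to the mean curvature flow with volume
constraint, arXiv:2301.10089.
\bibitem{JMOS} V. Julin, M. Morini, F. Oronzio, E. Spadaro, A sharp quantitative
Alexandrov inequality and applications to volume preserving geometric flows in 3D,
arXiv:2406.17691.
\bibitem{JN} V. Julin, J. Niinikoski, Quantitative Alexandrov theorem and
asymptotic behavior of the volume preserving mean curvature flow,
arXiv:2005.13800.
\bibitem{JN2} V. Julin, J. Niinikoski, Consistency of the flat flow solution to the
volume preserving mean curvature flow, arXiv:2206.05002.
\bibitem{KT} K. Kasai, Y. Tonegawa, A general regularity theory for weak mean
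curvature flow, Calc. Var. Partial Differential Equations 50 (2014).
\bibitem{LS} S. Luckhaus, T. Sturzenhecker, Implicit time discretization for the
mean curvature flow equation, Calc. Var. Partial Differential Equations 3 (1995).
\bibitem{Ma} F. Maggi, \emph{Sets of finite perimeter and geometric variational
problems}, Cambridge Univ. Press, 2012.
\bibitem{MR} S. Montiel, A. Ros, Compact hypersurfaces: the Alexandrov theorem for
higher order mean curvatures, in \emph{Differential geometry}, Longman, 1991.
\bibitem{MPS} M. Morini, M. Ponsiglione, E. Spadaro, Long time behavior of discrete
volume preserving mean curvature flows, J. Reine Angew. Math. 784 (2022).
\bibitem{MSS} L. Mugnai, C. Seis, E. Spadaro, Global solutions to the
volume-preserving mean-curvature flow, Calc. Var. Partial Differential Equations
55 (2016).
\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, Comm.
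Partial Differential Equations 32 (2007).
\bibitem{Si} L. Simon, \emph{Lectures on geometric measure theory}, Australian
National University, 1983.
\bibitem{So} H.~M. Soner, Motion of a set by the curvature of its boundary, J.
Differential Equations 101 (1993).
\bibitem{ST} S. Stuvard, Y. Tonegawa, End-time regularity theorem for Brakke flows,
Math. Ann. 390 (2024).
\bibitem{Vi} E. Villa, On the outer Minkowski content of sets, Ann. Mat. Pura Appl.
188 (2009).
\bibitem{Wa} N.~A. Watson, \emph{Introduction to heat potential theory}, Amer.
Math. Soc., 2012.
\bibitem{Wh} B. White, Currents and flat chains associated to varifolds, with an
application to mean curvature flow, Duke Math. J. 148 (2009).
\end{thebibliography}

\end{document}
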